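# Global finite-energy weak solutions for the Hookean dumbbell, Oldroyd-B and viscoelastic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions in the energy class, for every finite-energy datum on the two- or three-dimensional torus, for the Hookean dumbbell model, the Oldroyd-B model (in renormalized form) and incompressible Hookean viscoelasticity. The models carry the full drag term and no centre-of-mass or stress diffusion, and the stress has no defect measure. The solutions satisfy the free-energy inequality with any prescribed fraction $1-\varepsilon$ of the dissipation, and the exact energy equality after time $\varepsilon$. In the first two models they converge exponentially to equilibrium. For a dense set of data there are infinitely many solutions that satisfy the exact energy equality at all times. Thus Leray–Hopf solutions of these systems are not unique, even in two dimensions and without forcing.

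## 1. Introduction

### 1.1 The systems

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $d\in\{2,3\}$, let $\nu>0$, and write $(\nabla u)_{ij}=\partial_ju_i$. We couple

$$\mathcal N(u)+\nabla p=\operatorname{div}C,\qquad \operatorname{div}u=0,\qquad \mathcal N(u):=\partial_tu+\operatorname{div}(u\otimes u)-\nu\Delta u, \tag{NS}$$

to one of three laws for the conformation tensor $C$.

*Hookean dumbbells* ($\kappa>0$, $q\in\mathbb R^d$):
$$\partial_t\psi+\operatorname{div}(u\psi)+\operatorname{div}_q(\nabla u\,q\,\psi)=\tfrac\kappa2\operatorname{div}_q(\nabla_q\psi+q\psi),\qquad C=\int q\otimes q\,\psi\,dq. \tag{H}$$

*Oldroyd-B* ($\kappa>0$):
$$\partial_tC+u\cdot\nabla C=\nabla u\,C+C\,\nabla u^T+\kappa(I-C). \tag{O}$$

*Viscoelasticity* ($\kappa=0$):
$$\partial_tF+u\cdot\nabla F=\nabla u\,F,\qquad \operatorname{div}F^T=0,\qquad \det F=1,\qquad C=FF^T. \tag{V}$$

The free energy and its dissipation are
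$$\mathcal E=\tfrac12\|u\|_2^2+\int\mathcal H\,dx,\qquad \mathcal D=\nu\|\nabla u\|_2^2+\tfrac\kappa2\int\mathcal I\,dx .$$
With $M$ the standard Gaussian density, $\mathcal H$ and $\mathcal I$ are as follows.

| | $\mathcal H$ | $\mathcal I$ |
|---|---|---|
| (H) | $\int\psi\log(\psi/M)\,dq$ | $4\int\lvert\nabla_q\sqrt{\psi/M}\rvert^2M\,dq$ |
| (O) | $\frac12(\operatorname{tr}C-\log\det C-d)$ | $\operatorname{tr}(C+C^{-1}-2I)$ |
| (V) | $\frac12\lvert F\rvert^2$ | $0$ |

Smooth solutions satisfy $\mathcal E'=-\mathcal D$.

A **finite-energy datum** is a datum with $\mathcal E(0)<\infty$ of the following form. The velocity $u_0\in L^2$ is divergence-free and has mean zero, which is a Galilean normalization. For (H), $\psi_0\ge0$ and $\int\psi_0\,dq=1$. For (O), $C_0>0$. For (V), $F_0$ satisfies the two constraints. In each case $C_0\in L^1$ is positive definite almost everywhere.

An **energy-class solution** attains its datum and has the following properties.

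- $u\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$.
- $\psi$, $C$ or $F$ is continuous on $[0,\infty)$ with values in $L^1((1+|q|^2)\,dx\,dq)$, $L^1$ or $L^2$, respectively.
- $\mathcal E$ is locally bounded and $\mathcal D$ is locally integrable.
- (NS), (H) and (V) hold in distributions.

At this regularity $\nabla u\,C$ need not be integrable. We therefore require (O) in renormalized form:
$$\partial_t\Phi(C)+\operatorname{div}(u\Phi(C))=\Phi'(C):\big(\nabla u\,C+C\nabla u^T+\kappa(I-C)\big)$$
in distributions, for all $\Phi\in C^1$ with $|\Phi'(C)|\le c(1+|C|)^{-1/2}$.

### 1.2 Previous results

The decay theory of Schonbek [21] and Luo–Yin [18] for large weak solutions of dumbbell models assumes co-rotational drag and finitely extensible springs. The existence theory needs similar assumptions.

- Lions and Masmoudi [17] obtained global weak solutions for the co-rotational Oldroyd model.
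- Masmoudi treated the full drag term for FENE springs [19], and for the FENE-P, Giesekus and Phan-Thien–Tanner models [20]. There the dissipation gives better than $L^1$ control of the stress. For Hookean springs it gives only $L^1$ control.
- With spatial diffusion added, large-data solutions exist in two dimensions [1, 2, 6]. In three dimensions, even with diffusion, Barrett–Süli [2] and Dębiec–Süli [9] obtain solutions of the Hookean model only up to a defect measure in the stress.
- For (V), global solutions are known near equilibrium [14, 16], including for the small discontinuous data of Hu and Lin [12]; see also [22].
- Convex integration has been applied to a hypoviscous version of (V) [5], and to a compressible version below the energy class [15].

To my knowledge, the existence of global weak solutions for general large data was open for each of (H), (O) and (V), in both dimensions and even for smooth data. See [9, 12] for discussions.

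### 1.3 New results

Each theorem holds for all three systems and for $d=2,3$.

**Theorem 1 (existence).** Let $\omega:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $\omega(0)=0$ and $\omega(t)>0$ for $t>0$. Every finite-energy datum has a global energy-class solution with
$$\mathcal E(t)+\int_0^t\mathcal D=\mathcal E(0)+\omega(t)\qquad\text{for all }t\ge0. \tag{1.1}$$

The function $\omega$ can be as small as we like, and small enough to be absorbed by the dissipation.

**Theorem 2 (dissipative solutions).** Let $0<\varepsilon<1$. Every finite-energy datum has a global energy-class solution with
$$\mathcal E(t)+(1-\varepsilon)\int_0^t\mathcal D\le\mathcal E(0)\quad(t\ge0),\qquad \mathcal E(t)+\int_s^t\mathcal D=\mathcal E(s)\quad(\varepsilon\le s\le t).$$
For (H) and (O), the first inequality holds between any two times $0\le s\le t$, and
$$\mathcal E(t)\le\mathcal E(0)\,e^{-(1-\varepsilon)c_0t},\qquad c_0=\min(8\pi^2\nu,\kappa).$$

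**Theorem 3 (non-uniqueness).** There is a set of finite-energy data, dense in the norms above, each of which has infinitely many global energy-class solutions satisfying
$$\mathcal E(t)+\int_s^t\mathcal D=\mathcal E(s)\qquad\text{for all }0\le s\le t.$$

**What is not proved.** For an arbitrary datum I do not obtain $\varepsilon=0$ in Theorem 2. The solutions are built by convex integration. For smooth data they need not agree with the local classical solution, although the construction can be started at any time within its lifespan.

### 1.4 Method

We always solve the polymer equation exactly along particle paths, so the velocity is the only unknown. A regularization that is small in $L^1$ gives a solution with a positive defect measure and a flow that is Lipschitz for positive times. We then convert the defect into actual elastic stress.

A single thin shear layer cannot do this, because its viscous cost is comparable to the stress it creates. We use two shears. The first stretches the polymers in thin material layers and then stops. The second acts inside those layers, on a finer scale and at a small angle to them. The two stretch factors multiply, while the two viscous costs add. A stress of order one is thus produced by a velocity that is arbitrarily small in $L^2_tH^1_x$. This is Proposition 10.

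The subsolution framework and the passage to non-unique data follow De Lellis–Székelyhidi [8]. Wiedemann [23] used that framework for existence for the Euler equations. Concentrated profiles come from [3, 4] and transported phases from [13]. Convex integration that keeps a frozen-in field exact appears, for ideal MHD, in [11].

**Notation.** We write $|\cdot|$ for the Frobenius norm and $Du$ for the symmetric gradient. For mean-zero $v$, the symmetric matrix field
$$\mathcal Rv=\nabla\Delta^{-1}v+(\nabla\Delta^{-1}v)^T-(\operatorname{div}\Delta^{-1}v)I$$
has mean zero and divergence $v$. The operator $\mathcal R$ is bounded from $H^{-1}$ to $L^2$.

If $C_n\ge0$ and $C_n\to C\in L^1$ in measure, then
$$\limsup\|C_n-C\|_1\le\limsup\int\operatorname{tr}(C_n-C). \tag{1.2}$$
Indeed, $C_n-C$ is uniformly small outside sets of vanishing measure, and on those sets $|C_n-C|\le\operatorname{tr}C_n+\operatorname{tr}C$.

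## 2. The polymer equation along trajectories

Let $\mathcal U_T$ be the space of divergence-free, mean-zero fields in $L^2(0,T;H^1)$. We use three facts from DiPerna–Lions theory [7, 10].

1. Each $u\in\mathcal U_T$ has a unique measure-preserving flow $X_{t,s}$ from time $s$ to time $t$, and $X_{t,r}\circ X_{r,s}=X_{t,s}$ almost everywhere.
2. If $u_n$ is bounded in $\mathcal U_T$ and $u_n\to u$ in $L^2_{t,x}$, then for each $s$ we have $X^n_{t,s}\to X_{t,s}$ in measure, uniformly in $t$.
3. If $f\in L^\infty_tL^2_x$ and $f_\ell$ denotes spatial mollification, then $u\cdot\nabla f_\ell-(\operatorname{div}(uf))_\ell\to0$ in $L^1_{t,x}$.

For almost every $a$, the matrix $A(t)=\nabla u(t,X_{t,0}(a))$ lies in $L^2(0,T)$. Define $G_{t,s}$ by $\partial_tG_{t,s}=AG_{t,s}$ and $G_{s,s}=I$. Then $\det G_{t,s}=1$. We regard a quantity attached to a trajectory as a function either of the label $a$ or of the current position $x=X_{t,0}(a)$. Its $L^p$ norms are the same in both descriptions.

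Set
$$C[u](t)=e^{-\kappa t}G_{t,0}C_0(a)G_{t,0}^T+\kappa\int_0^te^{-\kappa(t-s)}G_{t,s}G_{t,s}^T\,ds. \tag{2.1}$$
This solves (O) as an ODE along trajectories, also when $\kappa=0$.

For (V), set $F[u]=G_{t,0}F_0(a)$. For (H), let $\psi[u](t,x,\cdot)$ be the density of $e^{-\kappa t/2}G_{t,0}q_0+q_1$. Here $q_0$ has density $\psi_0(a,\cdot)$, and $q_1$ is an independent centred Gaussian whose covariance is the last term of (2.1). In both cases the conformation tensor is exactly $C[u]$. All these formulas can be restarted at any time.

**Lemma 4.**

(a) If $u_n\to u$ in $\mathcal U_T$ and $t_n\to t$, then $C[u_n](t_n)\to C[u](t)$ in measure. The same holds for $F$, and for $\psi$ as an $L^1(dq)$-valued function. If $t=0$, it suffices that $u_n$ is bounded in $\mathcal U_T$.

(b) Suppose $\int_s^T\|Du\|_\infty\le L$. For $r,t\in[s,T]$, the map $X_{t,r}$ is $e^L$-Lipschitz and its gradient is $G_{t,r}$. Two solutions of (O) along this flow satisfy $\|(C-C')(t)\|_1\le e^{2L}\|(C-C')(s)\|_1$.

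(c) Suppose in addition that $C[u](s)\in L^1$, that $u_n\to u$ in $\mathcal U_T$, that $u_n=u$ on $[0,s]$, and that $\int_s^T\|Du_n\|_\infty$ is bounded. Then $C[u_n]\to C[u]$ in $C([s,T];L^1)$.

*Proof.* (a) By fact 2, measure preservation and Lusin's theorem, $A_n\to A$ in $L^2(dt\,da)$. Continuous dependence for linear ODEs gives the convergence as functions of $a$. The operators of composition with $X^n_{t_n,0}$ are unitary on $L^2$ and converge strongly to a unitary operator. Hence their inverses converge strongly, which gives the convergence as functions of $x$. If $t=0$, use instead that the integral of $|u_n|+|\nabla u_n|$ along trajectories over $[0,t_n]$ has $L^2$ norm $O(\sqrt{t_n})$.

(b) The identity $\frac d{dt}|Gv|^2=2Gv\cdot Du\,Gv$ bounds the operator norm of $G_{t,r}$ by $e^L$. The same bound holds for spatial mollifications of $u$, and for these $G=\nabla X$. Pass to the limit as in (a). The last assertion follows from (2.1).

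(c) By (b), along trajectories $|C[u_n](t)|\le c(1+|C[u](s)|)$. This family is uniformly integrable. So (a) gives $L^1$ convergence along every sequence $t_n\to t$ in $[s,T]$. This yields both continuity and uniform convergence. ∎

Write $E[u](t)=\|u(t)\|_2^2+\int\operatorname{tr}C[u](t)$, and let $E_0$ be its initial value.

**Lemma 5.** Let $u\in\mathcal U_T$ satisfy $u(0)=u_0$ and $\sup_tE[u]<\infty$. Then $\psi[u]$, $C[u]$ and $F[u]$ solve their evolution equations in the sense of §1.1, and
$$\mathcal E(t)+\int_0^t\mathcal D-\mathcal E(0)=\frac{E[u](t)-E_0}2+\int_0^t\Big(\nu\|\nabla u\|_2^2+\frac\kappa2\int(\operatorname{tr}C[u]-d)\Big). \tag{2.2}$$
If $C[u]$ is continuous in $L^1$, then $\psi[u]$ and $F[u]$ are continuous in the norms of §1.1.

*Proof.* The equations hold along almost every trajectory. Compose a test function with the flow and integrate in $a$. All terms are integrable, so the weak formulations follow. The continuity follows from Lemma 4(a) and Scheffé's lemma.

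To prove (2.2), it suffices to show that along trajectories
$$\big(\mathcal H-\tfrac12\operatorname{tr}C\big)'+\tfrac\kappa2\mathcal I=\tfrac\kappa2(\operatorname{tr}C-d). \tag{2.3}$$
One then integrates in $t$ and $a$, using $\mathcal H,\mathcal I\ge0$.

For (V), (2.3) is trivial. For (O), it follows from $(\log\det C)'=\kappa(\operatorname{tr}C^{-1}-d)$.

For (H), substitute $q=\Lambda y$ with $\Lambda=e^{-\kappa t/2}G_{t,0}$. The density $f$ of $y$ solves the heat equation $\partial_tf=\frac\kappa2\operatorname{div}_y(\Lambda^{-1}\Lambda^{-T}\nabla_yf)$. Its coefficients depend only on $t$, and its datum has finite entropy and second moment. The entropy identity for the heat equation (de Bruijn's identity) gives, in integrated form on $[0,t]$,
$$\Big(\int\psi\log\psi\,dq\Big)'=\frac{\kappa d}2-\frac\kappa2\int\frac{|\nabla_q\psi|^2}\psi\,dq .$$
Since $\mathcal H=\int\psi\log\psi+\frac12\operatorname{tr}C+\text{const}$ and $\mathcal I=\int|\nabla_q\psi|^2/\psi-2d+\operatorname{tr}C$, this is (2.3). ∎

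## 3. Subsolutions

Given a continuous *budget* $\Omega(t)\ge0$, define
$$W[u](t)=e^{-\kappa t}E_0+\int_0^te^{-\kappa(t-s)}\big(\kappa d+\kappa\|u\|_2^2-2\nu\|\nabla u\|_2^2\big)\,ds+\Omega(t),$$
and define the *gap* $g[u]=W[u]-E[u]$. For a continuous nondecreasing $\omega$ with $\omega(0)=0$ we take
$$\Omega(t)=2\int_0^te^{-\kappa(t-s)}\,d\omega(s). \tag{3.1}$$
By (2.2) and an integrating factor, (1.1) is then equivalent to $g[u]\equiv0$.

**Definition.** A *subsolution* on $[0,T]$ is a pair $(u,R)$ with the following properties.

- $u\in\mathcal U_T$ is weakly continuous in $L^2$, $u(0)=u_0$, and $g[u](t)\ge0$ for all $t$.
- $R(t)$ is a weak-* measurable family of positive semidefinite matrix measures. The total mass $r(t)$ of $\operatorname{tr}R(t)$ satisfies $r\le g[u]$ almost everywhere.
- $\mathcal N(u)+\nabla p=\operatorname{div}(C[u]+R)$ in distributions.
- In case (V), $\operatorname{div}F[u]^T=0$.

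It is *strict* if, for every $s>0$,
$$\int_s^T\|Du\|_\infty\,dt<\infty\qquad\text{and}\qquad\operatorname*{ess\,inf}_{[s,T]}\,(g[u]-r)>0. \tag{3.2}$$

By Gronwall's inequality, $E[u]$, $r$ and $\|u\|_{\mathcal U_T}$ are bounded in terms of $E_0$, $T$ and $\sup\Omega$. The equation then gives, for smooth divergence-free $\phi$,
$$\Big|\int(u(t)-u(s))\cdot\phi\Big|\le c_\phi|t-s|. \tag{3.3}$$

These bounds and the first condition in (3.2) imply
$$u\in C((0,T];L^2),\qquad C[u]\in C((0,T];L^1),\qquad g[u]\in C((0,T]). \tag{3.4}$$
For $C[u]$ this is Lemma 4(c). For $u$, test the equation with $u$ mollified twice in space. This gives $|\frac d{dt}\|u_\ell\|_2^2|\le2\nu\|\nabla u\|_2^2+c\|Du\|_\infty$, uniformly in $\ell$. So $\|u\|_2$ is continuous on $(0,T]$, and weak continuity becomes strong.

**Lemma 6.** Let $(u_n,R_n)$ be subsolutions on $[0,1]$ with the same datum and uniformly bounded budgets $\Omega_n$. Suppose $t_n\to0$ and $\Omega_n(t_n)\to0$. Then the states at time $t_n$ converge to the datum in the norms of §1.1.

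*Proof.* By (3.3), $u_n(t_n)\rightharpoonup u_0$. By Lemma 4(a), the polymer variables converge in measure. Also
$$\limsup E[u_n](t_n)\le\limsup W[u_n](t_n)\le E_0 .$$
Both terms of $E$ are lower semicontinuous, so both converge. Now apply (1.2) and Scheffé's lemma. ∎

**Proposition 7.** If $\Omega>0$ on $(0,T]$, there is a strict subsolution on $[0,T]$. If also $\Omega(0)>0$, then (3.2) holds with $s=0$.

*Proof.* **Step 1: approximation.** Put $\delta=\Omega/(2d)$. For even $N$, let $P_N$ be the orthogonal projection onto divergence-free, mean-zero trigonometric polynomials of degree at most $N$. Solve
$$P_N\mathcal N(u_N)=P_N\operatorname{div}(C[u_N]+S_N),\qquad u_N=P_Nu_N,\qquad u_N(0)=P_Nu_0,$$
where
$$S_N=\delta(t)\,\frac{|Du_N|^{N-2}Du_N}{(1+\|Du_N\|_N^N)^{1-1/N}} .$$
Writing $\int C[u]:\nabla\phi$ in labels shows that it is a causal, locally Lipschitz functional of $u\in C([0,T];\operatorname{ran}P_N)$. So Picard iteration gives a local solution.

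We have $\operatorname{tr}S_N=0$, $\|S_N\|_1\le\delta$, and
$$\int S_N:Du_N\ge\delta\,(\|Du_N\|_N-1)_+\ge\delta\,(c\|Du_N\|_\infty-1)_+ ,$$
with $c>0$ independent of $N$. The last step holds because, by Bernstein's inequality, $|Du_N|\ge\frac12\|Du_N\|_\infty$ on a ball of radius comparable to $1/N$.

Test the equation with $u_N$ and add the trace of (O). This gives
$$E[u_N](t)+2\int_0^te^{-\kappa(t-s)}\int S_N:Du_N\,dx\,ds\le W[u_N](t)-\Omega(t). \tag{3.5}$$
Hence $u_N$ exists on $[0,T]$. Moreover $E[u_N]$, $\|u_N\|_{\mathcal U_T}$ and $\int_0^T\delta\|Du_N\|_\infty$ are bounded uniformly in $N$.

By the Aubin–Lions lemma, a subsequence converges to some $u$: weakly in $\mathcal U_T$, strongly in $L^2_{t,x}$, and weakly in $L^2_x$ uniformly in time. By lower semicontinuity, $\int_0^T\delta\|Du\|_\infty<\infty$. Let $\bar C$ and $\bar S$ be the weak-* limits of $C[u_N]$ and of $S_N+|S_N|I\ge0$, as bounded families of measures.

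**Step 2: lower semicontinuity of the stress.** We claim that for each $t>0$ and each continuous matrix field $\Phi\ge0$,
$$\int C[u](t):\Phi\le\liminf_N\int C[u_N](t):\Phi. \tag{3.6}$$

*Case $\kappa=0$.* Each column $v_N$ of $F[u_N]$ is divergence-free, is bounded in $L^\infty_tL^2_x$, and solves
$$\partial_tv_N+\operatorname{div}(v_N\otimes u_N-u_N\otimes v_N)=0 .$$
A subsequence converges weakly in $L^2_x$, uniformly in time. The limit $v$ is divergence-free and solves the same equation with $u$. That is, $\partial_tv+u\cdot\nabla v=\nabla u\,v\in L^1_{t,x}$. Mollify in space, integrate along the flow and use fact 3. This shows $v'=Av$ along trajectories, so $v$ is the corresponding column of $F[u]$. Convexity gives (3.6). We also obtain $\operatorname{div}F[u]^T=0$.

*Case $\kappa>0$.* Regard all quantities as functions of the position at time $t$. For $0<s\le t$, the maps $X^N_{s,t}$ are equi-Lipschitz and converge uniformly. By the weak continuity of minors,
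$$G^N_{t,s}=\operatorname{adj}\nabla X^N_{s,t}\overset{*}{\rightharpoonup}G_{t,s}\quad\text{in }L^\infty .$$
Convexity and Fatou's lemma now handle the integral term in (2.1).

For the first term of (2.1), monotone convergence lets us replace $C_0^{1/2}$ by the bounded field $Y=C_0^{1/2}\mathbf 1_{\{|C_0|\le K\}}$. Put $Y_N=Y\circ X^N_{0,t}$, which converges in $L^2$ to $Y_\infty=Y\circ X_{0,t}$. The fields $V_N=G^N_{t,0}Y_N$ are bounded in $L^2$. It suffices to show that every subsequential weak limit $V$ equals $G_{t,0}Y_\infty$.

Let $\alpha_N=\int_0^s|A_N|\,dt'$, so that $\|\alpha_N\|_2\le c\sqrt s$. Where $\alpha_N\le1$ we have $|G^N_{s,0}-I|\le c\alpha_N$. Hence, everywhere,
$$|V_N-G^N_{t,s}Y_N|\le c\,\alpha_N\big(|G^N_{t,s}|+|V_N|\big).$$
Passing to the limit along the subsequence gives
$$\|V-G_{t,s}Y_\infty\|_1\le c\sqrt s\,\big(1+\sqrt{n(s)}\big),\qquad n(s)=\liminf_N\|G^N_{t,s}\|_2^2 .$$
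By (2.1) and Fatou's lemma, $n\in L^1(0,t)$. So $s\,n(s)\to0$ along some sequence $s\to0$. Since $G_{t,s}\to G_{t,0}$ almost everywhere, $V=G_{t,0}Y_\infty$. This proves (3.6).

**Step 3: conclusion.** By (3.6), $C[u]$ is bounded in $L^1$ and $R=\bar C-C[u]+\bar S\ge0$. The pair $(u,R)$ solves the required equation. From (3.5), for almost every $t$,
$$g[u]-r\ge\Omega-d\delta=\Omega/2 .$$
The proof of (3.4) applies, and shows that $g[u]\ge0$ for every $t$. ∎

**Extension.** For a budget of the form (3.1), a strict subsolution on $[0,T]$ extends to any longer interval. To see this, apply Proposition 7 from time $T$, with the state at time $T$ as datum and with budget
$$e^{-\kappa(t-T)}g[u](T)+2\int_T^te^{-\kappa(t-s)}\,d\omega(s).$$
This budget is positive, including at $t=T$. The gap of the new piece equals the gap of the concatenation, so the concatenation is strict.

## 4. Realizing a prescribed stress

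In this section $u$ is smooth on $[\sigma,\tau]\times\mathbb T^d$, and $C[u](\sigma)\in L^1$ is positive definite almost everywhere. We assume no further regularity of $C[u](\sigma)$.

On $C([\sigma,\tau];L^1)$ we use the norm $\|Y\|_*=\sup_t\|Y(t)\|_1$. For symmetric matrix fields we also use the seminorm
$$[Y]=\inf\Big\{\|Z\|_*:\ Z\text{ symmetric},\ \operatorname{div}Z=\operatorname{div}Y,\ \int Z\,dx=\int Y\,dx\Big\}.$$
Note that $[Y]\le\|Y\|_*$ and $|\int\operatorname{tr}Y\,dx|\le\sqrt d\,[Y]$.

An **$\eta$-realization** of a symmetric field $Q$ is a pair $(w,P)$ with the following properties. The field $w$ is smooth, divergence-free and mean-zero, with compact time support in $(\sigma,\tau)$. The field $P\in C([\sigma,\tau];L^1)$ is positive semidefinite. Finally,
$$\|w\|_\infty+\|\nabla w\|_{L^2_{t,x}}\le\eta,\qquad\|C[u+w]-C[u]-P\|_*\le\eta,\qquad[P-Q]\le\eta,$$
$$\mathcal N(u+w)-\mathcal N(u)=\operatorname{div}Z\quad\text{for a symmetric }Z\text{ with }\|Z\|_*\le\eta .$$

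### 4.1 One shear

Let $b\in\mathbb R^d$ and $k\in\mathbb Z^d$ be nonzero and orthogonal. Set
$$\varphi=k\cdot X_{\sigma,t}(x)\pmod 1,\qquad\xi=\nabla\varphi=G_{t,\sigma}^{-T}k,\qquad B=G_{t,\sigma}b .$$
With $D_t=\partial_t+u\cdot\nabla$ and $A=\nabla u$, we have
$$D_t\varphi=0,\qquad D_t\xi=-A^T\xi,\qquad D_tB=AB,\qquad B\cdot\xi=0 .$$

Write $\langle\Theta\rangle$ for the mean of a continuous 1-periodic function $\Theta$. Let $f\in C([\sigma,\tau];L^1)$. As the integer $\lambda$ tends to infinity,
$$\sup_t\Big|\int\big(\Theta(\lambda\varphi)-\langle\Theta\rangle\big)f\,dx\Big|\to0. \tag{4.1}$$
This is the Riemann–Lebesgue lemma in labels, which is uniform on compact subsets of $L^1$. If $\Theta$ is smooth, then also
$$\big[(\Theta(\lambda\varphi)-\langle\Theta\rangle)\,f\,B\otimes B\big]\to0. \tag{4.2}$$
By density it suffices to prove (4.2) for smooth $f$. Since $B\cdot\xi=0$, the divergence of the field in (4.2) is $(\Theta(\lambda\varphi)-\langle\Theta\rangle)\operatorname{div}(fB\otimes B)$. This is bounded, and by (4.1) it tends to zero in $C_tH^{-1}$. Apply $\mathcal R$ and add the spatial mean of the field, which also tends to zero.

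Fix $s\in[\sigma,\tau)$ and a smooth function $\gamma$ on $[s,\tau]\times\mathbb T^d$ that vanishes near $t=s$. Write $\dot\gamma=D_t\gamma$. Let $H$ be smooth and 1-periodic, and suppose $h=H''$ satisfies $\langle h^2\rangle=1$. Define
$$w_\lambda=\lambda^{-2}\operatorname{div}\Big(\dot\gamma\,H(\lambda\varphi)\,\frac{B\otimes\xi-\xi\otimes B}{|\xi|^2}\Big). \tag{4.3}$$
This field is divergence-free and has mean zero.

**Lemma 8.** As $\lambda\to\infty$ we have $\|w_\lambda\|_\infty\to0$. Moreover $\mathcal N(u+w_\lambda)-\mathcal N(u)=\operatorname{div}Z_\lambda$ with $Z_\lambda$ symmetric, and
$$\limsup\|\nabla w_\lambda\|_{L^2_{t,x}}\le c\|\dot\gamma\|_{L^2_{t,x}},\qquad\limsup\|Z_\lambda\|_*\le c\,\langle|h|\rangle\,\|\dot\gamma\|_* . \tag{4.4}$$
Here $c$ depends only on $\nu,u,b,k$.

Let $C$ and $C_\lambda$ solve (O) on $[s,\tau]$ with velocities $u$ and $u+w_\lambda$, and with the same $L^1$ datum at time $s$. Then
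$$\big\|C_\lambda-C-h(\lambda\varphi)(B\otimes z+z\otimes B)-h(\lambda\varphi)^2\beta\,B\otimes B\big\|_*\to0. \tag{4.5}$$
Here $z\in C([s,\tau];L^1)$ is linear in $\gamma$ and independent of $H$, and along trajectories of $u$,
$$\beta(t)=e^{-\kappa(t-s)}\gamma(t)^2\,(\xi\cdot C\xi)(s)+\kappa\int_s^te^{-\kappa(t-t')}\big(\gamma(t)-\gamma(t')\big)^2|\xi(t')|^2\,dt'. \tag{4.6}$$

*Proof.* Expanding (4.3) gives
$$w_\lambda=\lambda^{-1}\dot\gamma H'(\lambda\varphi)B+\lambda^{-2}H(\lambda\varphi)v$$
for a fixed smooth field $v$. Hence, uniformly,
$$w_\lambda,\ D_tw_\lambda=O(\lambda^{-1}),\qquad w_\lambda\cdot\xi=O(\lambda^{-2}),\qquad\nabla w_\lambda=\dot\gamma\,h(\lambda\varphi)\,B\otimes\xi+O(\lambda^{-1}).$$
Take
$$Z_\lambda=\mathcal R\big(D_tw_\lambda+w_\lambda\cdot\nabla u+w_\lambda\cdot\nabla w_\lambda\big)-2\nu Dw_\lambda .$$
The argument of $\mathcal R$ has mean zero and is $O(\lambda^{-1})$. So (4.4) follows from (4.1).

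Define $z$ and $\beta$, with zero data at time $s$, by
$$D_tz-Az+\kappa z=\dot\gamma\,C\xi,\qquad D_t\beta+\kappa\beta=2\dot\gamma\,z\cdot\xi. \tag{4.7}$$
Then $(D_t+\kappa)(\xi\cdot C\xi)=\kappa|\xi|^2$ and $(D_t+\kappa)(z\cdot\xi)=\dot\gamma\,\xi\cdot C\xi$. Integrating the three scalar equations gives (4.6).

Write $h$ for $h(\lambda\varphi)$, and let $C^{\rm app}=C+h(B\otimes z+z\otimes B)+h^2\beta B\otimes B$. We have $C^{\rm app}\xi=C\xi+h(z\cdot\xi)B$. Therefore (4.7) gives
$$D_tC^{\rm app}=\tilde AC^{\rm app}+C^{\rm app}\tilde A^T+\kappa(I-C^{\rm app}),\qquad\tilde A=A+\dot\gamma hB\otimes\xi .$$

Suppose first that $C(s)$ is smooth. Then $w_\lambda\cdot\nabla C^{\rm app}=O(\lambda^{-1})$, because $w_\lambda\cdot\xi=O(\lambda^{-2})$. Thus $C^{\rm app}$ solves (O) for $u+w_\lambda$ up to a uniform error $O(\lambda^{-1})$. Since $\nabla w_\lambda$ is bounded, Gronwall's inequality gives (4.5).

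Finally, $C_\lambda$ and $C^{\rm app}$ are Lipschitz functions of $C(s)$, from $L^1$ to $C_tL^1$, uniformly in $\lambda$. So (4.5) extends to $L^1$ data by density. ∎

### 4.2 Two shears

**Lemma 9.** Let $b\in\mathbb Z^d\setminus\{0\}$ and $B=G_{t,\sigma}b$. Let $\Gamma$ be smooth with compact time support in $(\sigma,\tau)$. For every $\eta>0$, the field $Q=\Gamma^2B\otimes B$ has an $\eta$-realization $(w,P)$. Moreover, $w$ is supported in a closed union of trajectories of $u$ whose time slices have measure at most $\eta$.

*Proof.* Choose $k\in\mathbb Z^d\setminus\{0\}$ orthogonal to $b$. Choose $\sigma'>\sigma$ strictly before the time support of $\Gamma$. Let $\zeta(t)$ be smooth, equal to $0$ near $\sigma$ and equal to $1$ on a neighbourhood of $[\sigma',\tau]$.

Let $z_*,\beta_*$ be the fields of Lemma 8 for $(b,k)$, with $s=\sigma$, $\gamma=\zeta$ and $C=C[u]$. By (4.6), $\beta_*(\sigma')$ is integrable and positive almost everywhere.

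We choose the parameters in the order $m,\theta,\lambda,H_2,\mu$. Constants $c$ are independent of all of them. Constants $c_m$ may depend on $m$, but not on the later parameters.

**Set-up.** For a large integer $m$, put
$$b'=b+k/m,\qquad k'=|k|^2b-m|b|^2k .$$
Then $b'\cdot k'=0$ and $b\cdot k'=|b|^2|k|^2\neq0$. Let $\varphi',\xi',B'$ be the fields associated with $(b',k')$ and the flow of $u$. They satisfy
$$|B'-B|\le c/m,\qquad B\cdot\xi'=b\cdot k' .$$

Choose a smooth function $f$, constant along trajectories of $u$, with
$$\|f^2\beta_*(\sigma')-1\|_1\le1/m. \tag{4.8}$$
To do so, approximate $\beta_*(\sigma')^{-1/2}$ by smooth functions in $L^2(\beta_*(\sigma')\,dx)$.

For small $\theta$, let $\chi$ be a smooth periodic function with $0\le\chi\le1$, whose support has measure at most $\theta$ and which equals $1$ on some interval. Choose $H$ supported in that interval, with $h=H''$ and $\langle h^2\rangle=1$. Then $\langle|h|\rangle\le\sqrt\theta$.

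**First shear.** Let $w_1$ be given by (4.3) with $(b,k)$, profile $H$, frequency $\lambda$ and $\gamma_1=\zeta/m$. It vanishes for $t\ge\sigma'$. Put $C_1=C[u+w_1]$.

By Lemma 8 and (4.1), for large $\lambda$ each of
$$\|w_1\|_\infty,\qquad\|\nabla w_1\|_{L^2_{t,x}},\qquad\|Z_\lambda\|_*,\qquad\|C_1-C\|_*$$
is at most $c/m$. At time $\sigma'$, (4.5) gives
$$\xi'\cdot C_1\xi'=\xi'\cdot C\xi'+\frac2m\,h(\lambda\varphi)(b\cdot k')(z_*\cdot\xi')+\frac{(b\cdot k')^2}{m^2}\,h(\lambda\varphi)^2\beta_*+o(1) \tag{4.9}$$
in $L^1$, as $\lambda\to\infty$.

**Second shear.** On $[\sigma',\tau]$ the velocity is again $u$, and the conformation tensor is $C_1$. Apply Lemma 8 there with $(b',k')$, $s=\sigma'$, datum $C_1(\sigma')$, and
$$\gamma_2=\frac m{b\cdot k'}\,e^{\kappa(t-\sigma')/2}\,\chi(\lambda\varphi)\,f\,\Gamma .$$
The factor $\chi(\lambda\varphi)$ is constant along trajectories, and its support has measure at most $\theta$ at each time. Hence
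$$\|\dot\gamma_2\|_{L^2_{t,x}}\le c_m\sqrt\theta\qquad\text{for every }\lambda. \tag{4.10}$$

Let $z_2,\beta_2$ be the resulting fields, extended by zero to $[\sigma,\sigma']$. Insert (4.9) into (4.6) and estimate each contribution in $\|\cdot\|_*$ as $\lambda\to\infty$.

- The integral term of (4.6) and the first term of (4.9) contribute at most $c_m\theta$, by (4.1).
- The second term of (4.9) contributes at most $c_m\langle|h|\rangle\le c_m\sqrt\theta$.
- The third term contributes exactly $h(\lambda\varphi)^2\Gamma^2f^2\beta_*(\sigma')$, since $\chi=1$ on the support of $h$.

Using (4.8), (4.1) and $|B'-B|\le c/m$, we obtain
$$\limsup_{\lambda\to\infty}\big\|\beta_2B'\otimes B'-h(\lambda\varphi)^2Q\big\|_*\le c/m+c_m\sqrt\theta .$$
By (4.2), $[(h(\lambda\varphi)^2-1)Q]\to0$. Choose $\theta\le1/m$ so small that $c_m\sqrt\theta\le1/m$, and then fix $\lambda$ large. This gives
$$[\beta_2B'\otimes B'-Q]\le c/m. \tag{4.11}$$

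Now $\gamma_2,z_2,\beta_2$ are fixed. Choose a profile $H_2$, with $h_2=H_2''$ and $\langle h_2^2\rangle=1$, for which $\langle|h_2|\rangle$ is as small as we need. Let $w_2$ be the corresponding field (4.3) at frequency $\mu$, and set
$$P=h_2(\mu\varphi')^2\,\beta_2\,B'\otimes B'\ge0 .$$
For $\langle|h_2|\rangle$ small and then $\mu$ large, the following hold.

- By (4.4) and (4.10), $\|w_2\|_\infty$, $\|\nabla w_2\|_{L^2_{t,x}}$ and $\|Z_\mu\|_*$ are at most $c/m$.
- By (4.5) and (4.1), $\|C[u+w_1+w_2]-C_1-P\|_*\le1/m$.
- By (4.2), $[P-\beta_2B'\otimes B']\le1/m$.

Together with (4.11), this shows that $(w_1+w_2,P)$ is a $(c/m)$-realization of $Q$. Both shears are supported in $\{\lambda\varphi\in\operatorname{supp}\chi\}$, which has the required form. Take $m$ large. ∎

**Proposition 10.** Let $Q\ge0$ be smooth, with compact time support in $(\sigma,\tau)$. Then $Q$ has an $\eta$-realization for every $\eta>0$.

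*Proof.* Take a fine smooth partition of unity whose squares sum to one. On each piece, freeze the matrix $G_{t,\sigma}^{-1}QG_{t,\sigma}^{-T}$, and discard the pieces where the frozen value is zero. Approximate each remaining matrix by a nonnegative combination of matrices $b\otimes b$ with $b\in\mathbb Z^d\setminus\{0\}$. This approximates $Q$ uniformly by a finite sum $\sum_{i=1}^n\Gamma_i^2B_i\otimes B_i$ of fields as in Lemma 9.

We realize such sums by induction on $n$, for all smooth $u$ at once. Apply Lemma 9 to the first term, with accuracy $\eta'$. Let $w$ be the perturbation and $K$ the union of trajectories that contains its support. Outside $K$, the velocities $u$ and $u+w$ have the same trajectories and the same $G$.

For $i\ge2$, let $\tilde B_i$ be the field obtained by transporting $b_i$ with $u+w$. Put $\tilde\Gamma_i=\Gamma_i|B_i|/|\tilde B_i|$. The field $\tilde\Gamma_i^2\tilde B_i\otimes\tilde B_i$ agrees with $\Gamma_i^2B_i\otimes B_i$ outside $K$ and has the same modulus everywhere. So their difference has $\|\cdot\|_*$ norm at most $c\eta'$, with $c$ independent of $w$.

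Apply the induction hypothesis to $u+w$ and these $n-1$ fields. Add the two realizations, and take $\eta'$ small. ∎

## 5. Removing the defect

From now on the budget has the form (3.1). We allow $\omega\equiv0$.

**Proposition 11.** Let $(u,R)$ be a strict subsolution on $[0,T]$. Let $J$ be a compact interval, possibly a point, contained in an open interval $J'\Subset(0,T)$. For every $\eta>0$ there is a strict subsolution $(\tilde u,\tilde R)$, with $\tilde u=u$ for $t\notin J'$, such that:

1. $\sup_t\|\tilde u-u\|_2+\|\tilde u-u\|_{\mathcal U_T}\le\eta$;
2. $g[\tilde u]\le\eta$ on $J$;
3. $\|C[\tilde u](t)-C[u](t)\|_1\le\mathbf 1_{J'}(t)\,g[u](t)+\eta$ for all $t$;
4. $\tilde R(t)-R(t)$ has total variation at most $\eta$ for $t\notin J'$.

*Proof.* Write $g=g[u]$ and $t_0=\inf J'$. Nothing will change before $t_0$. Choose $0<\alpha<\eta/4$ with $g-r\ge4\alpha$ almost everywhere on $[t_0,T]$. Choose $\sigma,\tau$ with $J\subset(\sigma,\tau)\Subset J'$. Take time cutoffs with values in $[0,1]$: $\chi\in C_c^\infty(J')$ equal to $1$ on $[\sigma,\tau]$, and $\zeta\in C_c^\infty(\sigma,\tau)$ equal to $1$ on $J$.

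**Smoothing.** Let the subscript $\ell$ now denote mollification in space and time. Put $v=u+\chi(u_\ell-u)$ and $\Sigma=C[u]-u\otimes u$. Then, for some pressure,
$$\mathcal N(v)+\nabla p=\operatorname{div}\big(C[v]+(1-\chi)R+\chi R_\ell+Z_1\big),$$
where
$$Z_1=(1-\chi)\Sigma+\chi\Sigma_\ell-(C[v]-v\otimes v)+\chi'\mathcal R(u_\ell-u).$$
By (3.4), $v-u\to0$ in $C_tL^2\cap\mathcal U_T$ as $\ell\to0$. The integral $\int_{t_0}^T\|Dv\|_\infty$ stays bounded. So Lemma 4(c) gives $C[v]\to C[u]$ in $L^1$, uniformly in time. Hence $\sup_t\|Z_1\|_1\to0$.

The function $r_\ell=\int\operatorname{tr}R_\ell\,dx$ is a time average of $r$, and $g$ is continuous. So $r_\ell\le g-3\alpha$ on $\operatorname{supp}\chi$ for small $\ell$. Choose a smooth $\rho(t)\ge0$ with
$$g-3\alpha\le r_\ell+d\rho\le g-\alpha\qquad\text{on }[\sigma,\tau].$$

**Realization.** The field $v$ is smooth on $[\sigma,\tau]$. Apply Proposition 10 to $v$ and
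$$Q=\zeta^2(R_\ell+\rho I).$$
Let $(w,P)$ be the realization, extended by zero outside $[\sigma,\tau]$, and set $\tilde u=v+w$. Below, $o(1)$ denotes a quantity that can be made small, uniformly in time, by choosing first $\ell$ and then the accuracy of the realization.

We have $\|C[\tilde u]-C[v]-P\|_1=o(1)$ on all of $[0,T]$. For $t>\tau$ this follows from Lemma 4(b), because $Q(\tau)=0$ gives $\|P(\tau)\|_1\le\int\operatorname{tr}P(\tau)=o(1)$.

Since $\zeta^2\rho I$ has zero divergence,
$$\mathcal N(\tilde u)+\nabla p=\operatorname{div}\big(C[\tilde u]+(1-\chi)R+(\chi-\zeta^2)R_\ell+Z\big)$$
with $Z$ symmetric and $\|Z\|_1=o(1)$. Define
$$\tilde R=(1-\chi)R+(\chi-\zeta^2)R_\ell+Z+|Z|I\ge0 .$$
The last term is absorbed by the pressure.

Since $\int\operatorname{tr}P=\int\operatorname{tr}Q+o(1)$, we have
$$g[\tilde u]=g-\zeta^2(r_\ell+d\rho)+o(1).$$
Therefore, almost everywhere on $[t_0,T]$,
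$$g[\tilde u]-\tilde r=g-\big\{(1-\chi)r+(\chi-\zeta^2)r_\ell+\zeta^2(r_\ell+d\rho)\big\}+o(1)\ge\alpha/2 .$$
The inequality holds because the expression in braces is a convex combination of numbers not exceeding $g-\alpha$.

In case (V), the columns of $F[\tilde u](t)$ for $t\ge t_0$ are push-forwards of those of $F[u](t_0)$ by a bi-Lipschitz measure-preserving map. So they remain divergence-free. Thus $(\tilde u,\tilde R)$ is a strict subsolution.

Properties 1 and 4 hold by construction. On $J$ we have $g[\tilde u]\le3\alpha+o(1)$, which gives property 2. Finally,
$$\|P\|_1\le\int\operatorname{tr}P\le\zeta^2g+o(1),$$
which gives property 3. ∎

**Proposition 12.** Let $(u,R)$ be a strict subsolution on $[0,T]$ and let $\eta>0$. There is a global energy-class solution with the same datum that satisfies (1.1), and whose velocity $u_*$ obeys $\sup_{[0,T]}\|u_*-u\|_2\le\eta$.

*Proof.* Start from $(u,R)$. At step $j\ge1$, extend the current subsolution to $[0,T+j]$. Then apply Proposition 11 with $J_j=[2^{-j},j]$ and $\eta_j=2^{-j}\eta$, and call the result $(u_j,R_j)$.

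By property 1, $u_j$ converges on bounded time intervals to some $u_*$, uniformly in $L^2$ and strongly in $L^2_tH^1_x$. By properties 2 and 3,
$$\|C[u_{j+1}](t)-C[u_j](t)\|_1\le\eta_j+\eta_{j+1}\qquad(t\in J_j).$$
So $C[u_j]$ converges in $L^1$, locally uniformly on $(0,\infty)$. By Lemma 4(a), the limit is $C[u_*]$.

On $J_j$ we have $0\le r_j\le g[u_j]\le\eta_j$. Hence $u_*$ solves (NS) with $C=C[u_*]$, and $g[u_*]\equiv0$. In case (V), $F[u_j](t)\to F[u_*](t)$ in $L^2$, so the divergence constraint holds in the limit.

Both $u_*$ and $C[u_*]$ are continuous for $t>0$, as locally uniform limits. The pair $(u_*,0)$ is a subsolution, so Lemma 6 gives continuity at $t=0$. Lemma 5 completes the proof. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

The budget (3.1) is positive for $t>0$. Apply Proposition 7 and then Proposition 12. ∎

### Proof of Theorem 2

**Systems (H) and (O).** We have $\mathcal I\ge2\mathcal H$. For (H) this is Gross's logarithmic Sobolev inequality. For (O) it follows from $\log y\le y-1$ applied to the eigenvalues of $C^{-1}$. With Poincaré's inequality, we get $\mathcal D\ge c_0\mathcal E$.

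If $\mathcal E(0)=0$, take the equilibrium solution. Otherwise there is $t_1\in(0,\varepsilon]$ such that every solution constructed in Theorem 1 with $\omega(t)\le t$ satisfies
$$\mathcal E\ge\mathcal E(0)/2\qquad\text{on }[0,t_1].$$
If not, there would be such solutions and times $t_n\to0$ with $\mathcal E_n(t_n)<\mathcal E(0)/2$. This contradicts Lemma 6 and the lower semicontinuity of $\mathcal E$.

Apply Theorem 1 with
$$\omega(t)=\min\{1,\varepsilon c_0\mathcal E(0)/2\}\,\min\{t,t_1\}.$$
Then $\omega'\le\varepsilon\mathcal D$ almost everywhere, and $\omega$ is constant on $[\varepsilon,\infty)$. By (1.1),
$$\mathcal E'\le-(1-\varepsilon)\mathcal D\le-(1-\varepsilon)c_0\mathcal E ,$$
and all the assertions follow.

**System (V).** If $u_0=0$ and $\operatorname{div}C_0$ is a gradient, take the stationary solution. If $u_0\ne0$, set $\omega_*=1$. In the remaining case, choose a smooth divergence-free $\phi$ with $\int C_0:\nabla\phi=1$, and set $\omega_*=1/(4\|\nabla\phi\|_\infty)$.

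Let $\mu(t)$ be the infimum of $\int_0^t\mathcal D$ over all solutions constructed in Theorem 1 with $\omega\le\omega_*$. We claim that $\mu(t)>0$ for $t>0$.

Suppose instead that there are such solutions with $u_n\to0$ in $\mathcal U_t$. By (3.3), $u_n(s)\rightharpoonup0$ for every $s\le t$. In particular $u_0=0$, and (NS) gives
$$\int_0^t\!\!\int C[u_n]:\nabla\phi\to0 .$$
On the other hand, $C[u_n](s)\to C_0$ in measure by Lemma 4(a). So (1.1) and (1.2) give $\limsup\|C[u_n](s)-C_0\|_1\le2\omega_*$. The displayed integral then has lower limit at least $t/2$, a contradiction.

The function $\mu$ is nondecreasing. Apply Theorem 1 with
$$\omega(t)=\min\Big\{\omega_*,\ \varepsilon\int_0^{\min(t,\varepsilon)}\mu(s)\,ds\Big\}.$$
Then $\omega(t)\le\varepsilon\mu(t)\le\varepsilon\int_0^t\mathcal D$, and $\omega$ is constant on $[\varepsilon,\infty)$. ∎

### Proof of Theorem 3

Fix a finite-energy datum and a small $t_*>0$. Let $\omega(t)=\min(t,t_*)$, and take a strict subsolution on $[0,2]$ from Proposition 7.

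**Closing the gap at one time.** Apply Proposition 11 repeatedly, with
$$J=\{t_*\},\qquad J'_j=\big((1-2^{-j})t_*,\,(1+2^{-j})t_*\big),\qquad\eta_j\le2^{-j}.$$
Outside $J'_j$, properties 1, 3 and 4 show that step $j$ changes $g-r$ by $O(\eta_j)$. Choose $\eta_j$ so small that, on $[(1+2^{-j})t_*,2]$, this change is at most $4^{-j}$ times the current essential infimum of $g-r$.

The velocities converge to some $u$, uniformly in $L^2$ and in $\mathcal U_2$. Away from $t_*$ the sequence of velocities is eventually constant, and the defects converge in total variation to some $R$. By properties 2 and 3, the conformation tensors converge in $L^1$ at every time, including $t_*$. By Lemma 4(a), their limit is $C[u]$.

So $(u,R)$ is a subsolution with $g[u](t_*)=0$, and (3.2) holds for every $s>t_*$.

Take its state at time $t_*$ as a new datum. This datum has finite energy by (2.2). By Lemma 6, it converges to the original datum as $t_*\to0$. Data obtained in this way are therefore dense.

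Since $g[u](t_*)=0$ and $\omega$ is constant after $t_*$, the restriction of $(u,R)$ to $[t_*,2]$ is a strict subsolution for the new datum with *zero budget*.

**Infinitely many solutions.** Let $\phi\ne0$ be smooth, divergence-free and mean-zero, with compact time support in $(t_*,2)$. Put $u^y=u+y\phi$ and
$$Z^y=C[u]-C[u^y]+u^y\otimes u^y-u\otimes u+y\,\mathcal R(\partial_t\phi-\nu\Delta\phi).$$
This field vanishes near $t_*$. By Lemma 4(c), it tends to zero in $C_tL^1$ as $y\to0$, and $g[u^y]\to g[u]$ uniformly. Hence $(u^y,\,R+Z^y+|Z^y|I)$ is a strict subsolution with zero budget for all small $y$.

By Proposition 12, each $u^y$ is a limit in $L^\infty(t_*,2;L^2)$ of velocities of global energy-class solutions that start from the new datum and satisfy the exact energy equality. A finite set cannot have infinitely many points in its closure. So there are infinitely many such solutions. ∎

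## References

1. J. W. Barrett, S. Boyaval, Existence and approximation of a (regularized) Oldroyd-B model, *Math. Models Methods Appl. Sci.* 21 (2011).
2. J. W. Barrett, E. Süli, Existence of global weak solutions to the kinetic Hookean dumbbell model for incompressible dilute polymeric fluids, *Nonlinear Anal. Real World Appl.* 39 (2018).
3. R. Beekie, T. Buckmaster, V. Vicol, Weak solutions of ideal MHD which do not conserve magnetic helicity, *Ann. PDE* 6 (2020).
4. T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier–Stokes equation, *Ann. of Math.* 189 (2019).
5. K. Chen, J. Liu, Weak solutions of the three-dimensional hypoviscous elastodynamics with finite kinetic energy, arXiv:2104.11872.
6. P. Constantin, M. Kliegl, Note on global regularity for two-dimensional Oldroyd-B fluids with diffusive stress, *Arch. Ration. Mech. Anal.* 206 (2012).
7. G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna–Lions flow, *J. Reine Angew. Math.* 616 (2008).
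8. C. De Lellis, L. Székelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, *Arch. Ration. Mech. Anal.* 195 (2010).
9. T. Dębiec, E. Süli, On a class of generalised solutions to the kinetic Hookean dumbbell model for incompressible dilute polymeric fluids: existence and macroscopic closure, *Arch. Ration. Mech. Anal.* 249 (2025), 43.
10. R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).
11. A. Enciso, J. Peñafiel-Tomás, D. Peralta-Salas, Hölder continuous dissipative solutions of ideal MHD with nonzero helicity, preprint (2025).
12. X. Hu, F. Lin, Global solutions of two-dimensional incompressible viscoelastic flows with discontinuous initial data, *Comm. Pure Appl. Math.* 69 (2016).
13. P. Isett, *Hölder Continuous Euler Flows in Three Dimensions with Compact Support in Time*, Princeton University Press, 2017.
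14. Z. Lei, C. Liu, Y. Zhou, Global solutions for incompressible viscoelastic fluids, *Arch. Ration. Mech. Anal.* 188 (2008).
15. H. Li, P. Qu, Z. Zeng, M. Zhang, Sharp non-uniqueness for the hyper-viscous compressible 3D Oldroyd-type models: beyond the Lions exponent, arXiv:2609.15073.
16. F. Lin, C. Liu, P. Zhang, On hydrodynamics of viscoelastic fluids, *Comm. Pure Appl. Math.* 58 (2005).
17. P.-L. Lions, N. Masmoudi, Global solutions for some Oldroyd models of non-Newtonian flows, *Chinese Ann. Math. Ser. B* 21 (2000).
18. W. Luo, Z. Yin, The $L^2$ decay for the 2D co-rotation FENE dumbbell model of polymeric flows, arXiv:1710.08085.
19. N. Masmoudi, Global existence of weak solutions to the FENE dumbbell model of polymeric flows, *Invent. Math.* 191 (2013).
20. N. Masmoudi, Global existence of weak solutions to macroscopic models of polymeric flows, *J. Math. Pures Appl.* 96 (2011).
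21. M. E. Schonbek, Existence and decay of polymeric flows, *SIAM J. Math. Anal.* 41 (2009).
22. Y. Wang, Z. Xin, Y. Yuan, Global weak solutions of incompressible viscoelastic heat-conducting flows, arXiv:2611.38599.
23. E. Wiedemann, Existence of weak solutions for the incompressible Euler equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 28 (2011).
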